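# Curvature always binds: δ-interactions on surfaces and quantum layers in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an attractive δ-interaction of arbitrary strength $\alpha$, supported by an entire Lipschitz graph in $\mathbb R^3$ or by a more general unbounded Lipschitz surface, has spectrum strictly below $-\alpha^2/4$ unless the surface is a plane. In particular, every local deformation of a plane has a bound state at every coupling. The same method shows that the Dirichlet layer of width $2a$ about a complete surface has spectrum strictly below $(\pi/2a)^2$ unless the surface is a plane or a sphere. This proves the ground state conjecture for quantum layers, with no hypothesis on the total curvature. For δ-interactions on closed surfaces, the sphere is shown to be the unique maximizer of the lowest eigenvalue at given inradius. The proofs use μ-bubbles weighted by a positive solution of the Schrödinger equation.

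## 1. Introduction.

We study the bottom $\lambda(\alpha,\Gamma)$ of the spectrum of the operator $-\Delta-\alpha\delta_\Gamma$, $\alpha>0$, defined in $L^2(\mathbb R^3)$ by the form
$$
\int_{\mathbb R^3}|\nabla\psi|^2-\alpha\int_\Gamma|\psi|^2,\qquad \psi\in H^1(\mathbb R^3).
$$
Here $\Gamma$ is the Lipschitz boundary of an open set $\Omega$. For compact $\Gamma$ of class $C^{1,1}$, this operator belongs to the family of self-adjoint extensions constructed by Mantile, Posilicano and Sini [19]. Their Kreĭn formula shows that the essential spectrum does not depend on the surface, nor, for smooth $\Gamma$, does the absolutely continuous one. The geometry of $\Gamma$ shows in the bound states, and the basic question about such models is whether curvature creates them.

For a plane the spectrum is $[-\alpha^2/4,\infty)$. Our main result, Theorem 6.1, states that for every $\alpha>0$
$$
\lambda(\alpha,\Gamma)<-\alpha^2/4\quad\text{unless }\Gamma\text{ is a plane}.\tag{1.1}
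$$
It applies to all entire Lipschitz graphs, and to all their connected, compactly supported Lipschitz deformations, of any genus. No smallness, decay or symmetry is required. If $\Gamma$ is asymptotically flat, (1.1) gives an isolated eigenvalue (Corollary 6.4).

For bent, asymptotically straight curves in $\mathbb R^2$, binding at every coupling was proved by Exner and Ichinose [10]. They compare chord length with arc length, an argument which relies on curves being intrinsically flat. In $\mathbb R^3$, bound states were found for large $\alpha$ by Exner and Kondej [11], for small deformations of a plane in [12], and for conical surfaces in [3], [20]. The case of general $\alpha$ is among the open problems of [7]. To our knowledge it has remained open even for the graph of a smooth compactly supported function.

The corresponding question for the Dirichlet Laplacian on a layer of width $2a$ about a complete surface $\Sigma$ goes back to Duclos, Exner and Krejčiřík [6]. For a non-planar, asymptotically flat $\Sigma$ with integrable Gauss curvature $K$, an eigenvalue below $(\pi/2a)^2$ is known to exist if $\int K\le0$, if the layer is thin, or under various further geometric conditions [6], [4], [16], [17]. It is conjectured to exist always (see [16], [17]). Theorem 5.3 and Corollary 5.4 prove this, without assuming that $K$ is integrable.

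For closed curves of given length, the circle maximizes the lowest eigenvalue of the δ-interaction [9]. The analogue for surfaces of given area is false, while a substitute at given capacity holds for the critical coupling [8]. Theorem 5.1 gives a sharp comparison with the inscribed sphere, at every coupling for which that sphere binds.

All three results come from one observation. In one dimension, $-d^2/dt^2+m^2-m'$ has the null solution $\exp(-\int m)$. We consider its counterpart
$$
-\Delta+m^2-|\nabla m|.\tag{1.2}
$$
The choice $m=\pm\alpha/2$ on the two sides of $\Gamma$ gives $-\Delta-\alpha\delta_\Gamma+\alpha^2/4$. The choice $m=\kappa\tan\kappa t$, where $t$ is the signed distance from $\Sigma$, gives $-\Delta-\kappa^2$. If (1.2) is nonnegative, it has a positive solution $\varphi$. We minimize an area functional weighted by $\varphi^2$, and show that the minimizing surface $S$, with principal curvatures $k_1,k_2$, satisfies
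$$
-\Delta_S-\tfrac14(k_1-k_2)^2\ge0 .
$$
This is the effective operator familiar from the strong coupling and thin layer limits [11], [6]. Here it arises exactly, at any coupling, on an auxiliary surface.

The minimizing surfaces are Gromov's μ-bubbles [14], in the weighted form used by Chodosh and Li [5]. Weighting by a positive solution goes back to Schoen and Yau [22]. Related spectral width inequalities and rigidity theorems are proved in [15] and [1]. In scalar curvature geometry one usually discards the second fundamental form and excludes spheres by a topological hypothesis. In flat space we keep that term, and no such hypothesis is needed.

Sections 2 and 3 collect the facts we need on positive solutions and on μ-bubbles. The stability inequality is proved in Section 4. Section 5 applies it to closed surfaces and to layers. Unbounded δ-interactions, for which the minimizing surface may escape to infinity, are treated in Section 6.

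## 2. Preliminaries: positive solutions.

All functions are real-valued. We write $B(x,r)$ for an open ball and $\delta_\Gamma$ for the area measure on $\Gamma$. The letters $c,C$ denote positive constants which may change from line to line.

**Lemma 2.1.** *Let $\mu$ be a signed Radon measure on $\mathbb R^3$ such that*
$$
|\mu|(B(x,r))\le\Lambda r^2,\qquad x\in\mathbb R^3,\ r\le1.\tag{2.1}
$$

*(i) $\mu$ is infinitesimally form bounded with respect to $-\Delta$, and*
$$\int_{\overline{B(x,r)}}v^2\,d|\mu|\le C(\Lambda,r)\,\|v\|^2_{H^1(B(x,r+1))}.$$

*(ii) If $-\Delta+\mu\ge0$, there is $\varphi=e^p$, with $p\in H^1_{\rm loc}$, such that $\Delta p+|\nabla p|^2=\mu$ and*
$$
|p(x)-p(y)|\le C|x-y|^\beta\quad\text{for }|x-y|\le1.\tag{2.2}
$$
*Here $C$ and $\beta\in(0,1)$ depend only on $\Lambda$. For compactly supported Lipschitz $\psi$,*
$$
\int|\nabla\psi|^2+\int\psi^2d\mu=\int\varphi^2|\nabla(\psi/\varphi)|^2 .\tag{2.3}
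$$

*Proof.* On a ball $B$ write $\mu=\operatorname{div}b$, where $b$ is the gradient of the Newtonian potential of $1_B\mu$. The function $x\mapsto4^k|\mu|(B\cap B(x,2^{-k}))$ is bounded by $\Lambda$ and has $L^1$ norm $O(2^{-k})$. Summing over $k$ bounds $b$ in $L^4(B)$, in terms of $\Lambda$ and the radius of $B$. The same holds for $|\mu|$. Integration by parts and the compact embedding $H^1(B)\subset L^4(B)$ give (i).

The equation $\Delta\varphi=\varphi\mu$ is thus locally an equation in divergence form with lower order coefficients in $L^4$. Since $4>3$, the Harnack and Hölder estimates of [23] apply. Now use the usual exhaustion argument. Solve the Dirichlet problem for $-\Delta+\mu+1/j$ in $B(0,j)$, with a nonnegative source supported near the boundary, and normalize the solution at the origin. A subsequence converges to a positive solution $\varphi$ satisfying (2.2). Testing the equation for $p$ against $\psi^2$ gives (2.3). ∎

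For a smooth potential on a connected noncompact manifold, the existence of a smooth $\varphi>0$ satisfying (2.3) is classical (see [13, Theorem 1]).

For $p\in H^1_{\rm loc}$ and $m\in BV_{\rm loc}\cap L^\infty_{\rm loc}$ we define the distribution
$$
q(p,m):=m^2-|\nabla m|-\Delta p-|\nabla p|^2 .
$$

**Lemma 2.2.** *Let $p$ be locally Hölder continuous, let $W$ be continuous, and suppose that $q(p,m)\ge W$ near a compact set $X\subset\mathbb R^3$. Then there are smooth $p_j,m_j$ such that, on $X$,*
$$
q(p_j,m_j)\ge W-1/j,\qquad p_j\to p\ \text{ uniformly},\qquad m_j\to m\ \text{ in }L^1 .
$$
*The convergence is in $C^1$ on compact sets near which $p$ and $m$ are smooth. Any bound on $|m|$ is inherited by $m_j$, and a bound (2.2) is inherited by $p_j$ with $C+1$ in place of $C$.*

*Proof.* Denote mollification at scale $\tau$ by a subscript. The function $v=(m^2)_\tau-(m_\tau)^2$ tends to zero in $L^4$ near $X$. Hence there is a smooth $u$ with $-\Delta u=v$ on $X$ and $\|u\|_{C^1}\to0$ as $\tau\to0$. For $0<\theta<1$ put
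$$\tilde p=(1-\theta)(p_\tau+u),\qquad \tilde m=(1-\theta)m_\tau .$$
By convexity,
$$|\nabla\tilde p|^2\le(1-\theta)(|\nabla p|^2)_\tau+\theta^{-1}|\nabla u|^2,\qquad |\nabla m_\tau|\le|\nabla m|_\tau .$$
Therefore
$$
q(\tilde p,\tilde m)\ge(1-\theta)W_\tau-\theta\,(m_\tau)^2-\theta^{-1}|\nabla u|^2 .
$$
Choose first $\theta$ and then $\tau$ small. ∎

## 3. Preliminaries: weighted μ-bubbles.

Let $M$ be a flat three-dimensional Riemannian manifold. Given a continuous weight $\varphi=e^p$ and a locally bounded $m$, consider the functional
$$
\mathcal E(F)=\int_{\partial^*F}\varphi^2+2\int_Fm\,\varphi^2
$$
on sets of locally finite perimeter. We only compare sets which agree outside a compact set, and we restrict both integrals to a fixed relatively compact neighborhood of that set.

Let $U\Subset M$ be open and let $F_0$ have locally finite perimeter. By compactness and lower semicontinuity, $\mathcal E$ has a minimizer among the sets $F$ with $F\triangle F_0\subset\overline U$ (see [18]). We call it a *minimizer in $U$ with datum $F_0$*.

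We use the following standard regularity theorem.

**Lemma 3.1.** *Let $F$ be a minimizer in a Euclidean ball $B(x,1)$. Suppose that $|m|$ and the $\beta$-Hölder seminorm of $p$ are at most $\Lambda$ there. After a modification on a null set, $\partial F$ is a $C^{1,\beta/2}$ surface in the ball, and it is smooth if $p$ and $m$ are smooth.*

*Moreover, there is $r_0=r_0(\Lambda,\beta)\le1/2$ with the following property. If $x\in\partial F$, then in a cylinder of radius and half-height $r_0$ centered at $x$, the set $F$ is the subgraph of a function with slope at most $1$ and $C^{1,\beta/2}$ norm at most $1/r_0$.*

Indeed, $F$ minimizes perimeter in balls of radius $r$ up to an error $Cr^{2+\beta}$, so Tamanini's theorem [24] applies. The uniformity of $r_0$ follows from its small-excess form by compactness, because the nontrivial entire perimeter minimizers in $\mathbb R^3$ are half-spaces. Smoothness follows from Schauder estimates.

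**Lemma 3.2.** *Let $p,m,\rho$ be smooth near $\overline U$, with $\nabla\rho\neq0$. Put*
$$G=\operatorname{div}\big(\varphi^2\nabla\rho/|\nabla\rho|\big)+2m\varphi^2 .$$
*Let $t_-<t_0<t_+$. Suppose that $G>0$ on $\overline U\cap\{\rho\ge t_+\}$ and $G<0$ on $\overline U\cap\{\rho\le t_-\}$. Then a minimizer in $U$ with datum $\{\rho<t_0\}$ satisfies, up to null sets,*
$$\{\rho<t_-\}\subset F\subset\{\rho<t_+\}.$$

*Proof.* For almost every $t>t_+$, the divergence theorem on $F\cap\{\rho>t\}\subset\overline U$ gives
$$
0\ge\mathcal E(F)-\mathcal E(F\cap\{\rho<t\})\ge\int_{F\cap\{\rho>t\}}G .
$$
So $F\cap\{\rho>t\}$ is null. The other inclusion follows by passing to complements. ∎

## 4. The stability inequality.

In this section $p$ and $m$ are smooth, and $q=q(p,m)$. Let $S\subset M$ be a smooth surface with unit normal $\nu$, pointing out of $F$ when $S\subset\partial F$. Put $H=\operatorname{div}_S\nu=k_1+k_2$.

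Under a variation with compactly supported normal speed $\eta$, the derivative of $\mathcal E$ is $\int_S\varphi^2(H+2\partial_\nu p+2m)\eta$. The derivative of $H+2\partial_\nu p+2m$ is
$$
-\Delta_S\eta-2\nabla_Sp\cdot\nabla_S\eta+Z\eta,\qquad Z:=-k_1^2-k_2^2+2\nabla^2p(\nu,\nu)+2\partial_\nu m .\tag{4.1}
$$
We call $S$ *stable* if
$$
H+2\partial_\nu p+2m=0,\qquad \int_S\varphi^2\big(|\nabla_S\eta|^2+Z\eta^2\big)\ge0\quad\text{for all }\eta\in C_c^\infty(S).\tag{4.2}
$$
If $F$ is a minimizer in $U$, then $\partial F\cap U$ is stable.

**Theorem 4.1.** *If $S$ is stable, then for every compactly supported Lipschitz $\zeta$ on $S$,*
$$
\int_S\Big(\tfrac14(k_1-k_2)^2+q\Big)\zeta^2\le\int_S|\nabla_S\zeta|^2 .\tag{4.3}
$$

*Proof.* On $S$ one has
$$\Delta p=\Delta_Sp+H\partial_\nu p+\nabla^2p(\nu,\nu).$$
By (4.2), $(\partial_\nu p)^2+H\partial_\nu p=m^2-H^2/4$. The definition of $q$ then gives
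$$
\nabla^2p(\nu,\nu)=\tfrac14H^2-|\nabla m|-q-\varphi^{-1}\Delta_S\varphi .
$$
Since $\partial_\nu m\le|\nabla m|$,
$$
Z\le-\tfrac12(k_1-k_2)^2-2q-2\varphi^{-1}\Delta_S\varphi .
$$
Take $\eta=\zeta/\varphi$ in (4.2). Integration by parts gives
$$\int_S|\nabla_S\zeta|^2=\int_S\big(\varphi^2|\nabla_S\eta|^2-\eta^2\varphi\,\Delta_S\varphi\big).$$
Hence
$$
\int_S\Big(\tfrac12(k_1-k_2)^2+2q\Big)\zeta^2\le2\int_S|\nabla_S\zeta|^2-\int_S\varphi^2|\nabla_S\eta|^2 .\qquad∎
$$

Let $D_r(x)$ denote the closed intrinsic ball of $S$. The next proof follows Pogorelov's area estimate for stable minimal surfaces [21].

**Corollary 4.2.** *There is an absolute constant $C_0$ with the following property. If $S$ is stable, $\ell\ge2$, $D_\ell(x)$ is compact, and $q\ge-\ell^{-3}$ on $D_\ell(x)$, then*
$$
\int_{D_1(x)}\Big(\tfrac14(k_1-k_2)^2+q_+\Big)\le\frac{C_0}{\log\ell}.
$$

*Proof.* Let $r$ be the intrinsic distance from $x$, and let $A(R)$ be the area of $D_R(x)$ for $R\le\ell$. Put
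$$f=\tfrac14(k_1-k_2)^2+q+\ell^{-3}.$$
On $D_\ell(x)$, the function $f$ dominates the integrand in the statement. It also dominates the negative part $K_-$ of $K=k_1k_2$.

Up to the cut locus, the Jacobian $J$ of geodesic polar coordinates satisfies $J''\le K_-J$, $J(0)=0$ and $J'(0)=1$. Integrating three times in $r$, and then in the angle, gives
$$
A(R)\le\pi R^2+\tfrac12\int_{D_R(x)}K_-\,(R-r)^2 .
$$
By (4.3) with $\zeta=(R-r)_+$, the last integral is at most $(1+\ell^{-3}R^2)A(R)\le\frac32A(R)$. Thus $A(R)\le4\pi R^2$.

Now take $\zeta=\min\{1,(1-\log r/\log\ell)_+\}$ in (4.3). This gives
$$
\int_{D_1(x)}f\le\frac{4\pi+8\pi\log\ell}{(\log\ell)^2}+\frac{4\pi}{\ell}.\qquad∎
$$

## 5. Applications: closed surfaces and Dirichlet layers.

### 5.1. δ-interactions on closed surfaces.

A sphere of radius $R$ has a negative eigenvalue exactly when $\alpha R>1$. Its ground state is a multiple of $\sinh(\kappa|x|)/|x|$ inside and of $e^{-\kappa|x|}/|x|$ outside. The eigenvalue is $-\kappa^2$, where
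$$
\alpha=\kappa(1+\coth\kappa R).\tag{5.1}
$$

**Theorem 5.1.** *Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz open set containing a ball $B$ of radius $R>1/\alpha$. If $\Omega\ne B$, then*
$$\lambda(\alpha,\partial\Omega)<\lambda(\alpha,\partial B).$$

*Proof.* Let $B=B(0,R)$ and $\Gamma=\partial\Omega$, and let $\kappa$ solve (5.1). Suppose that $-\Delta-\alpha\delta_\Gamma+\kappa^2\ge0$. Choose a nonzero $W\in C_c^\infty(\Omega\setminus\overline B)$ with $0\le W\le\kappa^2/\sinh^2\kappa R$.

The operator $-\Delta-\alpha\delta_\Gamma+\kappa^2+W$ has essential spectrum $[\kappa^2,\infty)$. Its kernel is trivial, since a null vector would be a ground state of $-\Delta-\alpha\delta_\Gamma$ vanishing where $W>0$. So the operator is strictly positive. By Lemma 2.1(i), there are $c>0$ and $\epsilon\in(0,R)$ such that
$$
-\Delta-\alpha'\delta_\Gamma+\kappa^2+W\ge2c,\qquad\alpha':=\kappa\big(1+\coth\kappa(R-\epsilon)\big).
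$$
Lemma 2.1(ii) gives a function $p$, smooth off $\Gamma$, with
$$\Delta p+|\nabla p|^2=\kappa^2+W-\alpha'\delta_\Gamma-2c.$$

Take $L\ge1/\kappa$ such that $L^{-2}\le c$ and $\overline\Omega\subset B(0,L)$. On $\{\epsilon<|x|<2L\}$ define
$$
m(x)=\begin{cases}-\kappa\coth\kappa\big(\min\{|x|,R\}-\epsilon\big),&x\in\Omega,\\[2pt] \kappa+\big((2L-|x|)^{-1}-L^{-1}\big)_+,&x\notin\Omega .\end{cases}
$$
The jump of $m$ across $\Gamma$ is $\alpha'$. The function $m^2-|\nabla m|$ equals $\kappa^2$ in $B$, is at least $\kappa^2+W$ in $\Omega\setminus\overline B$, and is at least $\kappa^2-L^{-2}$ outside $\overline\Omega$. Thus $q(p,m)\ge c$.

Moreover, $m\to-\infty$ as $|x|\downarrow\epsilon$ and $m\to+\infty$ as $|x|\uparrow2L$. So the hypotheses of Lemma 3.2 on the sign of $G$ hold with $\rho=|x|$, near the two boundary spheres of a slightly smaller shell $U$. By Lemma 2.2 we can replace $(p,m)$ by a smooth pair for which these hypotheses persist and $q>0$ on $\overline U$.

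The boundary of the resulting minimizer is a nonempty, closed, stable surface in $U$. The choice $\zeta=1$ contradicts (4.3). ∎

**Remark 5.2.** Let $V_\kappa$ be the operator in $L^2(\partial\Omega)$ with kernel $e^{-\kappa|x-y|}/4\pi|x-y|$. It is the trace of the single-layer operator which enters the Kreĭn formula of [19, Section 5.4]. By the Birman–Schwinger principle, Theorem 5.1 says that
$$\|V_\kappa\|\ge\frac{1-e^{-2\kappa R}}{2\kappa}\qquad\text{for all }\kappa>0,$$
with equality only if $\Omega=B$.

### 5.2. Dirichlet layers.

Let $\Sigma$ be a smooth, complete, connected, oriented surface immersed in $\mathbb R^3$, with $a\sup_\Sigma|k_i|<1$. The layer is $M=\Sigma\times(-a,a)$, with the flat metric induced by $(y,t)\mapsto y+t\nu(y)$. This metric is uniformly equivalent to the product metric. If the map is injective, $M$ is the usual tubular neighborhood. Let $\lambda(M)$ be the bottom of the spectrum of the Dirichlet Laplacian on $M$.

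**Theorem 5.3.** *If $\Sigma$ is a plane or a round sphere, then $\lambda(M)=(\pi/2a)^2$. In every other case $\lambda(M)<(\pi/2a)^2$.*

*Proof.* The first statement follows by separation of variables. Put $\kappa=\pi/2a$ and suppose that $\lambda(M)\ge\kappa^2$. Let $\varphi=e^p$ be a positive solution of $\Delta\varphi=-\kappa^2\varphi$ on $M$, and let $m=\kappa\tan\kappa t$. Then $q(p,m)=0$. Set
$$G=\operatorname{div}(\varphi^2\nabla t)+2m\varphi^2 .$$

Suppose first that $G\equiv0$. Then $H+2\partial_\nu p+2m=0$ on every level surface of $t$. Formula (4.1) with $\eta=1$ gives $Z=0$, so $\Sigma$ is stable. Corollary 4.2 with $\ell\to\infty$ gives $k_1=k_2$. Hence $\Sigma$ is a plane or a sphere.

It remains to show that $G\not\equiv0$ is impossible.

*Step 1: a gain on a compact set.* Choose $g\in C_c^\infty(M)$ with $\int gG>0$. For small $s>0$, the smooth function
$$V_s=(m+sg)^2-|\nabla(m+sg)|$$
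equals $-\kappa^2$ outside $\operatorname{supp}g$. Moreover,
$$
V_s=-\kappa^2+s(2mg-\partial_tg)+O(s^2),\qquad\int\varphi^2(2mg-\partial_tg)=\int gG>0 .
$$
Fix $y_0\in\Sigma$. Let $b$ be the square of a function in $C_c^\infty(\Sigma)$ equal to $1$ near $y_0$, so that $|\nabla b|^2\le Cb$. Let $B\Subset M$ be a smooth connected open set containing
$$X=\operatorname{supp}g\,\cup\,\big(\operatorname{supp}b\times[-3a/4,3a/4]\big).$$

Write $\psi=\varphi w$ and split $w$ into its mean over $B$ and a remainder. By (2.3) and Poincaré's inequality, for a small $s$, fixed from now on,
$$
\int\big(|\nabla\psi|^2+V_s\psi^2\big)=\int\varphi^2\big(|\nabla w|^2+(V_s+\kappa^2)w^2\big)\ge c_1\int_B\psi^2 .
$$
Choose $W\in C_c^\infty(B)$ with $0\le W\le c_1$ and $W=c_1$ on $X$. There is a positive solution $\varphi_1=e^{p_1}$ of $\Delta\varphi_1=(V_s-W)\varphi_1$.

*Step 2: a gain across the whole layer.* Put $\rho=t+\tau b(y)\sin(\pi t/a)$. For small $\tau>0$, the map $t\mapsto\rho(y,t)$ is an increasing diffeomorphism of $(-a,a)$. Since $\cos(\pi t/a)\le-1/\sqrt2$ for $|t|\ge3a/4$, and $\nabla b\perp\nabla t$, we have
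$$|\nabla\rho|\le1-c\tau b\quad\text{outside }X.$$
For $\kappa'>\kappa$, define on $\{|\rho|<\pi/2\kappa'\}$
$$m_1=\kappa'\tan\kappa'\rho+sg,\qquad q_1=q(p_1,m_1),\qquad d=\pi/2\kappa'-|\rho|.$$
Fix $\tau$ so small that $q_1\ge c_1/2$ on $X$ for all $\kappa'$ close to $\kappa$. Outside $X$,
$$
q_1\ge\kappa^2-\kappa'^2+(\kappa'^2+m_1^2)(1-|\nabla\rho|).
$$
Given $\ell\ge2$, we can therefore choose $\kappa'$ so close to $\kappa$ that
$$
q_1\ge-\ell^{-3}\ \text{ everywhere},\qquad q_1\ge c_2\,d^{-2}\ \text{ where }b=1.\tag{5.2}
$$
Here and below the constants do not depend on $\ell$ or $\kappa'$.

*Step 3: the minimizer.* Let $\Sigma'$ be a large geodesic ball about $y_0$. The functions $p_1$ and $\rho$ are smooth up to $|\rho|=\pi/2\kappa'$, where $m_1\to\pm\infty$. So Lemma 3.2 applies to $(p_1,m_1)$ in $U=\{y\in\Sigma',\ |\rho|<a'\}$, for $a'$ close to $\pi/2\kappa'$.

We obtain a stable surface $S$ which stays away from $|\rho|=a'$ and meets the segment $\{y_0\}\times(-a,a)$ at a point $x$. If $\Sigma'$ is large enough, $D_\ell(x)$ is compact.

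On a ball of radius $c_3d(x)\le1$ about $x$, we have $b=1$, and $d$ is comparable to $d(x)$. On that ball $|m_1|+|\nabla p_1|\le C/d(x)$, by the interior gradient estimate for positive solutions. After rescaling, Lemma 3.1 shows that the part of $D_1(x)$ in this ball has area at least $c\,d(x)^2$. By (5.2),
$$\int_{D_1(x)}(q_1)_+\ge c_4>0 .$$
For large $\ell$ this contradicts Corollary 4.2. ∎

**Corollary 5.4.** *Suppose that $\Sigma$ is noncompact and not a plane, and that $k_1,k_2\to0$ at infinity. Then the Dirichlet Laplacian on $M$ has an isolated eigenvalue below $(\pi/2a)^2$.*

*Proof.* When the curvatures vanish at infinity, the essential spectrum is contained in $[(\pi/2a)^2,\infty)$ (see [6], [4], [16]). ∎

## 6. Applications: δ-interactions on unbounded surfaces.

We make the following hypotheses on $\Gamma=\partial\Omega$.

* **(Γ1)** $\Omega$ is uniformly Lipschitz. That is, in a ball of fixed radius about each point of $\Gamma$, it is a rotated subgraph with a fixed Lipschitz constant.
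* **(Γ2)** There is $o\in\Gamma$ such that every $y\in\Gamma$ is joined to $o$ by a curve in $\Gamma$ of length at most $C(1+|y|)$.
* **(Γ3)** Each of $\Omega$ and $\mathbb R^3\setminus\overline\Omega$ contains a curve going to infinity along which $\operatorname{dist}(x,\Gamma)\ge c|x|$.

They hold whenever $\Omega$ is a Lipschitz open set with connected boundary which coincides, outside a bounded set, with the subgraph of a Lipschitz function on $\mathbb R^2$.

**Theorem 6.1.** *Assume (Γ1)–(Γ3). If $\Gamma$ is not a plane, then $\lambda(\alpha,\Gamma)<-\alpha^2/4$ for every $\alpha>0$.*

By scaling we may take $\alpha=2$. Until the end of the proof we suppose that
$$
Q(\psi):=\int\big(|\nabla\psi|^2+\psi^2\big)-2\int_\Gamma\psi^2\ge0\quad\text{for all }\psi .
$$
Let $m=-1$ on $\Omega$ and $m=1$ elsewhere. Let $\varphi=e^p$ be given by Lemma 2.1 with $\mu=1-2\delta_\Gamma$, so that $q(p,m)=0$. Join the two curves in (Γ3) by a segment to obtain a curve $\gamma$. Then
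$$
\operatorname{dist}(y,\gamma)\ge c|y|-C,\qquad y\in\Gamma .\tag{6.1}
$$

For $y\in\Gamma$, we measure the failure of $\Omega$ to minimize $\mathcal E$ by
$$
d(y,r):=\varphi(y)^{-2}\max\big\{\mathcal E(\Omega)-\mathcal E(F):\ F\triangle\Omega\subset\overline{B(y,r)}\big\}.
$$
This quantity is nonnegative and nondecreasing in $r$. We show that $\Gamma$ is almost flat where $d$ is small, and that $m$ can be improved where it is not.

### 6.1. Flatness.

**Lemma 6.2.** *Let $y_j\in\Gamma$, $r_j\to\infty$ and $d(y_j,r_j)\to0$. Along a subsequence, $\Gamma-y_j$ converges locally in the Hausdorff sense to a plane $P$, and*
$$\varphi(y_j+\cdot)/\varphi(y_j)\to e^{-\operatorname{dist}(\cdot,P)}\quad\text{locally uniformly}.$$

*Proof.* Let $\Omega_j,\Gamma_j,m_j$ and $\varphi_j=e^{p_j}$ be the translates, normalized by $\varphi_j(0)=1$. Let $\mathcal E_j$ be the corresponding functional. By (Γ1) and (2.2), we may assume that $\Omega_j$ and $\Gamma_j$ converge to a uniformly Lipschitz set $\Omega_\infty$ and its boundary $\Gamma_\infty$, and that $\varphi_j\to\varphi_\infty>0$ locally uniformly.

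*Step 1: approximation by stable surfaces.* Fix an integer $n\ge2$ and put $\theta=n^{-3}/2$. The function $\sigma_j=m_j\min\{1,\operatorname{dist}(\cdot,\Gamma_j)\}$ is $1$-Lipschitz and has the sign of $m_j$. Hence
$$q(p_j,m_j+\theta\sigma_j)\ge-\theta .$$
By Lemma 2.2, approximate this pair on $\overline{B(0,2n+1)}$, within $1/j$, by a smooth pair with $q\ge-n^{-3}$. Let $F_j$ be a minimizer for the smooth pair in $B(0,2n)$, with datum $\Omega_j$.

Comparison with $\Omega_j$ bounds the perimeter of $F_j$ in $B(0,2n+1)$ uniformly in $j$. The same comparison then gives
$$
\mathcal E_j(F_j)-\mathcal E_j(\Omega_j)+2\theta\int_{F_j\triangle\Omega_j}|\sigma_j|\,\varphi_j^2\le o(1),\qquad j\to\infty .
$$
For large $j$ we have $\mathcal E_j(F_j)-\mathcal E_j(\Omega_j)\ge-d(y_j,r_j)$. Therefore $|F_j\triangle\Omega_j|\to0$.

Choosing $j=j(n)$ large, we obtain sets $F^n\to\Omega_\infty$ in $L^1_{\rm loc}$. Each $F^n$ is a minimizer in $B(0,2n)$ for a smooth pair with $q\ge-n^{-3}$. These pairs satisfy the bounds of Lemma 3.1 uniformly in $n$.

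*Step 2: the limit contains a plane.* Let $x\in\Gamma_\infty$. By Lemma 3.1, along a subsequence the surfaces $\partial F^n$ are graphs over a fixed disc near $x$, and they converge there in $C^1$ to $\Gamma_\infty$. By Corollary 4.2, $k_1-k_2\to0$ in $L^2$ on these graphs.

In graph coordinates $(x_1,x_2)$, the first two components of the normal satisfy
$$\partial_i\nu_k=\tfrac12H\delta_{ik}+O(|k_1-k_2|),\qquad i,k\in\{1,2\}.$$
So the normal of $\Gamma_\infty$ satisfies, in the sense of distributions,
$$\partial_2\nu_1=\partial_1\nu_2=0,\qquad\partial_1\nu_1=\partial_2\nu_2 .$$
It follows that $(\nu_1,\nu_2)=k(x_1,x_2)+\text{const}$ for a constant $k$. Thus $\Gamma_\infty$ is a piece of a plane or of a sphere near $x$. By connectedness, every component of $\Gamma_\infty$ is a plane or a sphere.

A spherical component would be at positive distance from the rest of $\Gamma_\infty$. This is impossible, because the $\Gamma_j$ are connected and unbounded. Hence $\Gamma_\infty$ contains a plane $P$ through the origin.

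*Step 3: identification of the limit.* We may assume that $\delta_{\Gamma_j}$ converges weakly to a measure $\varsigma$. Lower semicontinuity of the perimeter gives $\varsigma\ge\delta_{\Gamma_\infty}\ge\delta_P$. By Caccioppoli's inequality $\varphi_\infty\in H^1_{\rm loc}$, and $\Delta\varphi_\infty=\varphi_\infty(1-2\varsigma)$.

Put $\varphi_P=e^{-\operatorname{dist}(\cdot,P)}$, and let $\chi$ be Lipschitz with compact support. Apply (2.3) to $\psi=\chi\varphi_P$, once with $\varphi_\infty$ and once with $\varphi_P$. This gives
$$
\int\varphi_\infty^2|\nabla(\psi/\varphi_\infty)|^2+2\int\psi^2\,d(\varsigma-\delta_P)=\int\varphi_P^2|\nabla\chi|^2 .
$$
Let $\chi$ be the logarithmic cutoff between the radii $R$ and $R^2$. The right side is then $O(1/\log R)$. Letting $R\to\infty$ gives $\varphi_\infty=\varphi_P$ and $\varsigma=\delta_P$. In particular $\Gamma_\infty=P$. ∎

### 6.2. A strict supersolution along $\gamma$.

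**Lemma 6.3.** *Suppose that $\Gamma$ is not a plane. Then there are $m_1\in BV_{\rm loc}$ with $|m_1|\le1$, equal to $m$ beyond a fixed distance from $\Gamma$, and $p_1\in H^1_{\rm loc}$ satisfying (2.2), such that*
$$
q(p_1,m_1)\ge c\,e^{-\operatorname{dist}(\cdot,\gamma)} .
$$

*Proof.* Let $\epsilon>0$ be small, in a way to be specified in terms of the constants in (Γ2) and (6.1). By Lemma 6.2, for all large $r$ and all $y,y'\in\Gamma$,
$$
d(y,r)<1/r\ \text{ and }\ |y'-y|\le1\quad\Longrightarrow\quad|p(y')-p(y)|\le\epsilon .\tag{6.2}
$$
The same lemma with $y_j=o$ shows that $d(o,r)>0$ for some $r$. Fix $r$ so large that (6.2) holds and
$$o\in N:=\{y\in\Gamma:\ d(y,r)\ge1/r\}.$$
The constants below may depend on $r$, but not on the point $y$.

*Step 1: modification of $m$.* Let $N'\subset N$ be a maximal set for which the balls $B_y=B(y,r+1)$, $y\in N'$, are disjoint. For $y\in N'$, let $F_y$ attain $d(y,r)$. Put
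$$
\mu_y=\delta_\Gamma-\delta_{\partial^*F_y}-2\cdot1_{F_y\triangle\Omega}\,dx .
$$
This measure is supported in $\overline{B(y,r)}$, and
$$\int\varphi^2d\mu_y=\mathcal E(\Omega)-\mathcal E(F_y)\ge\varphi(y)^2/r .$$
Comparing $F_y$ with $F_y\setminus(B(x,t)\cap B(y,r))$, for $t\le1$, shows that $\mu_y$ satisfies (2.1) uniformly in $y$.

Let $\psi=\varphi w\in C_c^\infty(\mathbb R^3)$, and split $w$ into its mean over $B_y$ and a remainder. Lemma 2.1(i), Poincaré's inequality and (2.2) give
$$
\int\psi^2d\mu_y\ge c\int_{B_y}\psi^2-C\int_{B_y}\varphi^2|\nabla w|^2 .\tag{6.3}
$$

Let $m_y=-1$ on $F_y$ and $m_y=1$ elsewhere. For $0<s<1$, define $m_1=(1-s)m+s\,m_y$ on each $B_y$, and $m_1=m$ elsewhere. By convexity,
$$
m_1^2-|\nabla m_1|\ge\mu_1:=1-2\delta_\Gamma+2s\sum_{y\in N'}\mu_y .
$$
By (2.3) and (6.3), we can fix $s$ so small that
$$
Q_1(\psi):=\int|\nabla\psi|^2+\int\psi^2d\mu_1\ge\frac12\int\varphi^2|\nabla w|^2+c\sum_{y\in N'}\int_{B_y}\psi^2 .\tag{6.4}
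$$
Every point of $N$ is within $2r+2$ of $N'$. Another use of Poincaré's inequality therefore gives
$$
\int_{B(y,2)}\psi^2\le C\,Q_1(\psi),\qquad y\in N.\tag{6.5}
$$

*Step 2: propagation along $\Gamma$.* Let $y\in\Gamma$. Follow the curve in (Γ2) from $y$ towards $o$, in steps of length at most $1$, and stop at the first point that lies in $N$. This gives a chain $y=y_0,\dots,y_n\in N$ with $n\le C_1(1+|y|)$, where $C_1$ depends only on (Γ2). By (6.2), $\varphi(y)\le e^{\epsilon i}\varphi(y_i)$.

Let $w_i$ be the mean of $w$ over $B(y_i,2)$. By (6.4), (6.5) and Poincaré's inequality,
$$
\varphi(y_i)\,|w_{i+1}-w_i|\le C\,Q_1(\psi)^{1/2},\qquad\varphi(y_n)\,|w_n|\le C\,Q_1(\psi)^{1/2}.
$$
Summing along the chain, we obtain
$$
\int_{B(y,2)}\psi^2\le C(1+|y|)^2e^{2\epsilon C_1|y|}\,Q_1(\psi).
$$
Let $T=\{\operatorname{dist}(\cdot,\Gamma)<1\}$. Cover $T$ by the balls $B(y,2)$, where $y$ ranges over a maximal $1$-separated subset of $\Gamma$. We choose $\epsilon$ so that $2\epsilon C_1$ is less than the constant $c$ in (6.1). Summing over the cover then gives
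$$
\int_Te^{-\operatorname{dist}(\cdot,\gamma)}\psi^2\le C\,Q_1(\psi).\tag{6.6}
$$

*Step 3: propagation away from $\Gamma$.* Put $\omega=\min\{1,\operatorname{dist}(\cdot,\Gamma)\}\,e^{-\operatorname{dist}(\cdot,\gamma)/2}$. Since $\omega$ vanishes on $\Gamma$, (2.3) gives
$$
\int\omega^2\psi^2\le Q(\omega\psi)=\int\varphi^2|\nabla(\omega w)|^2\le2\int\varphi^2|\nabla w|^2+2\int|\nabla\omega|^2\psi^2 .
$$
Outside $T$ we have $2|\nabla\omega|^2\le\omega^2/2$. In $T$ we have $2|\nabla\omega|^2\le5e^{-\operatorname{dist}(\cdot,\gamma)}$. Together with (6.4) and (6.6), this yields
$$
Q_1(\psi)\ge c\int_{\mathbb R^3}e^{-\operatorname{dist}(\cdot,\gamma)}\psi^2 .
$$
Lemma 2.1(ii), applied to $\mu_1-c\,e^{-\operatorname{dist}(\cdot,\gamma)}$, provides $p_1$. ∎

### 6.3. Proof of Theorem 6.1.

Suppose that $\Gamma$ is not a plane, and take $(p_1,m_1)$ from Lemma 6.3. Put $\varphi_1=e^{p_1}$. By (2.2), there is $h\ge1$ such that
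$$
\int_{\partial B(x,1)}\varphi_1^2\le h\int_{B(x,1)}\varphi_1^2\qquad\text{for all }x .\tag{6.7}
$$

Let $\ell\ge2$, and choose $L\ge1$ with $2L^{-2}\le\ell^{-3}$. Define
$$g(t)=h\ \text{ for }t\le1,\qquad g(t)=\min\big\{h,\big((t-1)^{-1}-L^{-1}\big)_+\big\}\ \text{ for }t>1 .$$
Then $(1+g)^2-|g'|\ge1-L^{-2}$. By (Γ3), there are points $x_\pm\in\gamma$ such that $m_1=\pm1$ on $B(x_\pm,L+2)$. The function
$$m_2=m_1+g(|\cdot-x_+|)-g(|\cdot-x_-|)$$
satisfies $|m_2|\le h+1$ and
$$q(p_1,m_2)\ge c\,e^{-\operatorname{dist}(\cdot,\gamma)}-L^{-2}.$$

Let $\gamma'$ be the arc of $\gamma$ between $x_-$ and $x_+$. Let $U$ be a ball containing the $(\ell+3)$-neighborhood of $\gamma'$. By Lemma 2.2, approximate $(p_1,m_2)$ on $\overline U$ by a smooth pair with
$$
q\ge c\,e^{-\operatorname{dist}(\cdot,\gamma)}-\ell^{-3}.\tag{6.8}
$$
Let $F$ be a minimizer for this pair in $U$, with empty datum.

If the approximation is close enough, $F$ does not contain $B(x_+,1)$: by (6.7), removing this ball would lower $\mathcal E$. Likewise $F$ meets $B(x_-,1)$, since otherwise adding that ball would lower $\mathcal E$. The $1$-neighborhood of $\gamma'$ is connected, so it contains a point $x$ of the stable surface $S=\partial F\cap U$.

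The ball $D_\ell(x)$ is compact. By Lemma 3.1, the area of $D_1(x)$ is bounded below independently of $\ell$. For large $\ell$, (6.8) therefore gives $\int_{D_1(x)}q_+\ge c'$, with $c'>0$ independent of $\ell$. This contradicts Corollary 4.2. ∎

### 6.4. Bound states.

Call $\Gamma$ *asymptotically flat* if, for all $R,\epsilon>0$ and all $y\in\Gamma$ outside a bounded set depending on $R$ and $\epsilon$, the set $\Gamma\cap B(y,R)$ lies in the graph of an $\epsilon$-Lipschitz function over some plane. Examples are all local deformations of a plane, and all Lipschitz graphs whose first derivatives, or whose second derivatives, tend to zero at infinity.

**Corollary 6.4.** *Let $\Gamma$ be asymptotically flat, satisfy (Γ1)–(Γ3), and not be a plane. Then, for every $\alpha>0$, the operator $-\Delta-\alpha\delta_\Gamma$ has an isolated eigenvalue below $-\alpha^2/4$.*

*Proof.* By Theorem 6.1, it suffices to show that there is no essential spectrum below $-\alpha^2/4$. For an $\epsilon$-Lipschitz graph, the one-dimensional bound on vertical lines shows that the form is at least $-\frac14\alpha^2(1+\epsilon^2)\|\psi\|^2$.

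Take a locally finite partition of unity $\sum\chi_i^2=1$, with supports of diameter less than $R$ and $\sum|\nabla\chi_i|^2\le CR^{-2}$. The preceding bound applies to $\chi_i\psi$ for all but finitely many $i$. Along a singular Weyl sequence, the remaining functions $\chi_i\psi$ tend to zero in $L^2$, by Rellich's theorem. The IMS localization formula shows that the essential spectrum lies above $-\frac14\alpha^2(1+\epsilon^2)-CR^{-2}$. Let $\epsilon\to0$ and $R\to\infty$. ∎

**Remark 6.5.** The attractive $\delta'$-interaction has the form $\int_{\mathbb R^3\setminus\Gamma}|\nabla u|^2-\beta^{-1}\int_\Gamma|[u]|^2$, where $[u]$ is the jump of $u$. As observed in [2], on functions $u=(1-2\cdot1_\Omega)\psi$ it reduces to the δ-form with $\alpha=4/\beta$. So, under the hypotheses of Theorem 6.1, it has spectrum strictly below the planar threshold $-4/\beta^2$, for every $\beta>0$.

**Remark 6.6.** Some thickness of both sides, as in (Γ3), is needed. A circular cylinder satisfies (Γ1) and (Γ2), but $\lambda(\alpha,\Gamma)\to0$ as its radius tends to zero. We do not claim that (Γ2) and (Γ3) are the weakest possible conditions.
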